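\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\LL}{\mathsf L}
\newcommand{\A}{\mathcal A}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\begin{document}

\title{Junctions of absolutely minimal\\ tree-valued mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a regularity theory for absolutely minimal Lipschitz extensions from Euclidean domains to trees. Off a closed set of codimension two such a mapping is locally real-valued. Its vanishing orders below $4/3$ are quantized, and each of them forces the phases to be arranged like the vertices of a regular simplex. The least order of a junction is $9/8$, and the points of this order form a manifold along which three phases meet at $120$ degrees.
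\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subseteq\R^n$ be open and connected, $n\ge2$, and let $(T,d)$ be an $\R$-tree. A continuous mapping $u:\Omega\to T$ is called {\bf $\infty$-harmonic} if for every $t\in T$ the function $v=d(t,u(\cdot))$ satisfies
$$
\Delta_\infty v\eqdef \nabla^2v[\nabla v,\nabla v]\ge0
$$
in the viscosity sense. Naor and Sheffield~\cite{NS} proved that for a finite metric tree $T$ these are exactly the {\bf absolutely minimal Lipschitz extensions} (AMLEs), and that Lipschitz boundary values have a unique AMLE. We determine here how such mappings behave where they branch.

A {\bf branch} at $t\in T$ is a component of $T\setminus\{t\}$. A {\bf phase} at $x\in\Omega$ is the preimage of a branch at $u(x)$, provided that $x$ lies in its closure. Let $N(x)$ be the number of phases at $x$, and write
$$
M(x,r)\eqdef\max_{|y-x|\le r}d(u(x),u(y)),\qquad
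\ord(x)\eqdef\lim_{r\to0}\frac{\log M(x,r)}{\log r}.
$$
For $j\ge1$ let $\Theta_j=\arccos(-1/j)$ be the angle between two vertices of a regular $j$-dimensional simplex, seen from its center, and put
$$
k_j\eqdef\frac{\pi^2}{\Theta_j(2\pi-\Theta_j)}.
$$
Thus $k_1=1$, $k_2=9/8$, $k_3=1.181\ldots$, and $k_j$ increases to $4/3$.

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $u:\Omega\to T$ be $\infty$-harmonic and nonconstant.
\begin{enumerate}
\item Every point has a neighborhood that is mapped into a finite subtree. The order exists, is finite, and is upper semicontinuous.
\item At each $x$, either $\ord(x)\ge4/3$, or there is $j\in\{1,\dots,n\}$ such that
$$\ord(x)=k_j\qquad\text{and}\qquad N(x)=j+1.$$
In the second case, the phases of any tangent map at $x$ contain mutually tangent round cones whose axes point to the vertices of a regular $j$-dimensional simplex.
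\item The set $\Sigma=\{\ord>1\}$ is closed in $\Omega$, has Hausdorff dimension at most $n-2$, and is discrete if $n=2$. Off $\Sigma$, the mapping is locally a real-valued $\infty$-harmonic function. Outside a set of dimension at most $n-3$ (empty if $n=2$), the order has the form $m^2/(4m-4)$ with $m\ge2$ an integer.
\item If $\ord(x)=9/8$ then, for every $\alpha<1$, the set $\Sigma$ is near $x$ an $(n-2)$-dimensional manifold with a bi-H\"older parametrization of exponent $\alpha$. At each of these points of $\Sigma$, every tangent map is the planar $120$ degree junction $Y$, extended trivially in $n-2$ variables.
\end{enumerate}
\end{theorem}

By part (1), near $x$ the mapping takes values in a star with $N(x)$ legs. A {\bf tangent map} at $x$ is a subsequential limit of $u(x+r\,\cdot)/M(x,r)$ as $r\to0$. The mapping $Y$ is homogeneous of degree $9/8$ and is written down in~\eqref{eq:Y}. Theorem~\ref{thm:main} comes with a growth estimate whose constant is universal.

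\begin{corollary}\label{cor:growth}
Let $N=N(x)$. Put $\kappa=k_{N-1}$ if $N\le n+1$, and $\kappa=4/3$ otherwise. Then
$$
M(x,r)\le2(r/R)^{\kappa}M(x,2R)\qquad\text{whenever}\quad r\le R<\tfrac12\operatorname{dist}(x,\partial\Omega).
$$
The exponent $\kappa$ is optimal for every $2\le N\le2n$.
\end{corollary}

The rest of the introduction reviews related work and describes the proof.

\subsection{Background}
For energy minimizing maps into trees, the singular set has codimension two by work of Gromov and Schoen~\cite{GS}. Sun~\cite{Sun} treated $\R$-trees and proved local finiteness of the image. The least order of a junction is then $3/2$, and Ognibene and Velichkov~\cite{OV} described the interfaces near points of this order, in analogy with Taylor's theorem on soap films~\cite{Tay}. This theory rests on Almgren's frequency formula, whose proof uses an energy and integration by parts. Neither is available for AMLEs.

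The theory of real-valued AMLEs goes back to Aronsson and Jensen; see~\cite{ACJ}. In the plane they are $C^{1,\alpha}$ by Evans and Savin~\cite{ES}, and Xu~\cite{Xu} recently proved that they are $C^{1,1/3}$ and have discrete critical sets. A $C^{1,\alpha}$ estimate for $n\ge3$ appears in the preprint~\cite{OAI}. We do not use these regularity theorems. Combined with Theorem~\ref{thm:main}, they show that the gradient does not vanish off $\Sigma$, so that the interfaces between phases are $C^{1,\alpha}$ hypersurfaces there.

We know of no earlier description of the junctions of tree-valued AMLEs. Theorem~\ref{thm:main} applies also to $T=\R$, but the orders $k_2,\dots,k_n$ occur only when the target branches.

\subsection{A three spheres theorem}
Our substitute for the frequency is a quantity $A_k(x,r)$, defined for every $k>1$ in Section~\ref{sec:three}. It is the least amplitude with which Aronsson's planar solution of degree $k$~\cite{Aro} dominates both the values and the slopes of $u$ on the sphere of radius $r$ around $x$.

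\begin{theorem}\label{thm:three}
If $0<r_1<r<r_2<\operatorname{dist}(x,\partial\Omega)$ then $A_k(x,r)\le\max\{A_k(x,r_1),A_k(x,r_2)\}$.
\end{theorem}

This is a gradient bound in the spirit of Modica's~\cite{Mod}, and most of our information comes from its case of equality. We do not show that tangent maps are homogeneous. We show instead that a tangent map of order $k>1$ coincides with Aronsson's solution on a family of planar sectors of a fixed angle $\Theta(k)$, and that these sectors are in equilibrium along their common edges. The angle is obtuse exactly when $k<4/3$. The rigidity of obtuse configurations of vectors, familiar from Rankin's work on spherical codes~\cite{Ran}, then produces the simplex.

\subsection{Some open questions}
Our arguments give no rate of convergence to tangent maps, and they leave the following open.

\begin{question}
Are tangent maps unique? Is the manifold in Theorem~\ref{thm:main}(4) of class $C^{1,\alpha}$?
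\end{question}

\begin{question}
For $j\ge3$, are the phases of a tangent map of order $k_j$ exactly the Voronoi cones of the simplex?
\end{question}

\subsection{An application}
Naor and Sheffield proposed tree-valued AMLEs as a way to reconstruct a missing piece of a surface that separates three or more regions of $\R^3$. Theorem~\ref{thm:main} describes the result. The reconstructed surface has empty interior, and three regions meet only on a set of dimension at most one. The junctions of order less than $4/3$ have the two patterns seen in soap films: curves along which three sheets meet at equal angles, and points where four regions meet in tetrahedral position.

\section{Preliminaries}

We write $B(x,r)$ for the closed ball. Viscosity subsolutions and supersolutions of $\Delta_\infty v=0$ are called subharmonic and superharmonic; the classical Laplacian never appears. These notions are local, are stable under locally uniform limits, and obey the comparison principle on bounded open sets~\cite{Jen,ACJ}. A subharmonic $v$ satisfies comparison with cones~\cite{CEG}:
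\begin{equation}\label{eq:cone}
v(y)-v(x)\le\frac{|y-x|}{r}\Big(\max_{B(x,r)}v-v(x)\Big),\qquad y\in B(x,r).
\end{equation}
Moreover, by a lemma of Armstrong and Smart~\cite{AS}, $V=\max_{B(\cdot,h)}v$ satisfies
\begin{equation}\label{eq:AS}
V(x)-\min_{B(x,h)}V\le\max_{B(x,h)}V-V(x).
\end{equation}

The {\bf slope} of $u$ is the upper semicontinuous function $\LL u(x)=\lim_{r\to0}\Lip_{B(x,r)}(u)$. If $u$ is $\infty$-harmonic then~\eqref{eq:cone} gives
\begin{equation}\label{eq:slope}
\LL u(x)\le M(x,r)/r.
\end{equation}
Once a base point $o\in T$ is chosen we write $|t|=d(o,t)$.

Let $K$ be relatively closed in an open set $O\subseteq\R^m$. A vector $\omega$ is a {\bf proximal normal} to $K$ at $\zeta_0$ if $\omega\cdot(\zeta-\zeta_0)\le C|\zeta-\zeta_0|^2$ for $\zeta\in K$ near $\zeta_0$. In this case $\varphi=\omega\cdot(\zeta-\zeta_0)-(C+1)|\zeta-\zeta_0|^2$ has a strict local maximum on $K$ at $\zeta_0$, and so does
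\begin{equation}\label{eq:test}
\varphi_J=\varphi+J\varphi^2\qquad\text{for every }J>0.
\end{equation}
At $\zeta_0$ its gradient is $\omega$ and its Hessian is $\nabla^2\varphi+2J\,\omega\otimes\omega$. We use the following standard viability theorem~\cite[Ch.~4, \S2]{CLSW}.

\begin{lemma}\label{lem:viable}
Let $\Xi$ be an upper semicontinuous map from $O$ to nonempty compact convex subsets of $\R^m$. Suppose that for every proximal normal $\omega$ at any $\zeta\in K$ there is $\xi\in\Xi(\zeta)$ with $\omega\cdot\xi\le0$. Then from each point of $K$ there starts a solution of $\zeta'\in\Xi(\zeta)$ in $K$, which continues forever or until it leaves every compact subset of $O$.
\end{lemma}

The next lemma is a form of Bony's maximum principle~\cite{Bon}.

\begin{lemma}\label{lem:bony}
Suppose that $v\ge U$ on an open set, where $v$ is superharmonic, $U$ is smooth and $\Delta_\infty U=0$. Then $\{v=U\}$ is a union of gradient lines of $U$.
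\end{lemma}

\begin{proof}
Let $\omega$ be a proximal normal to $\{v=U\}$ at $x_0$. As $\e\downarrow0$, the function $v-U-\e\varphi_J$ has local minima tending to $x_0$, and $\Delta_\infty(U+\e\varphi_J)\le0$ at these points. Dividing by $\e$ gives $\nabla^2\varphi_J[\nabla U,\nabla U]+2\nabla^2U[\nabla U,\omega]\le0$ at $x_0$. Since $J$ is arbitrary, $\omega\cdot\nabla U(x_0)=0$. Apply Lemma~\ref{lem:viable} to $\pm\nabla U$.
\end{proof}

\section{A differential inequality for the slope}

In this section and the next, $u$ is $\infty$-harmonic and $o\in T$ is fixed. The following proposition is proved by doubling variables, in the manner of Ishii and Lions~\cite{IL}.

\begin{proposition}\label{prop:bernstein}
Let $G(x,w)$ be smooth and positive near $(x_0,|u(x_0)|)$, with $G(x,w')\le G(x,w)$ whenever $w'\ge|w|$. Suppose that $\LL u(x)\le G(x,|u(x)|)$ near $x_0$, with equality at $x_0$. Then there is a unit vector $\nu\in\R^n$ such that, at $(x_0,|u(x_0)|)$, the vector $\xi=(\nu,G)$ satisfies
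$$
\xi\cdot\nabla G=0,\qquad \nabla^2G[\xi,\xi]+\frac{|G_x|^2-(G_x\cdot\nu)^2}{G}\ge0.
$$
\end{proposition}

\begin{proof}
Adding $|x-x_0|^4$ to $G$, we may assume that $\LL u\le G(x,|u|)-|x-x_0|^4$ on a small ball around $x_0$. For $x,y$ in this ball let $\bar x=(x+y)/2$, and let $m$ be the midpoint of $[u(x),u(y)]$. For small $\eta>0$ put
$$
\Psi(x,y)=d(u(x),u(y))-|x-y|\big(G(\bar x,|m|)-\eta\big)-K|x-y|^2.
$$
Integrating the slope along $[x,y]$ shows that, for a suitable $K$ independent of $\eta$,
$$\Psi\le|x-y|\big(\eta-|\bar x-x_0|^4-|x-y|\big).$$
Equality at $x_0$ implies that $\Psi$ is positive somewhere. So $\Psi$ has a positive maximum at an interior pair $(x,y)$ with $0<\delta\eqdef|x-y|<\eta$ and $|\bar x-x_0|^4<\eta$. In particular $u(x)\neq u(y)$.

Label the pair so that $|u(x)|\ge|u(y)|$. Then $m\in[o,u(x)]$. The function $v_1=|m|+d(m,u)$ is subharmonic and $v_2=|m|-d(m,u)$ is superharmonic. For $(x',y')$ near $(x,y)$ the geodesic $[u(x'),u(y')]$ agrees with $[u(x),u(y)]$ near $m$. Hence its length is $v_1(x')-v_2(y')$, and its midpoint $m'$ satisfies $|m'|\ge|v_1(x')+v_2(y')|/2$. By the monotonicity of $G$, the function $\psi(x',y',v_1(x'),v_2(y'))$ has a local maximum at $(x,y)$, where
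$$
\psi(x,y,w_1,w_2)=w_1-w_2-|x-y|\Big(G\Big(\frac{x+y}2,\frac{w_1+w_2}2\Big)-\eta\Big)-K|x-y|^2.
$$
Note that $\psi_{w_1}>0>\psi_{w_2}$. Let $e=(x-y)/\delta$ and $g=G-\eta+2K\delta$. At the maximum point, $p_1=-\psi_x/\psi_{w_1}$ and $p_2=-\psi_y/\psi_{w_2}$ are given by
$$
p_1=\frac{ge+\delta G_x/2}{1-\delta G_w/2},\qquad p_2=\frac{ge-\delta G_x/2}{1+\delta G_w/2}.
$$
We claim that for all $\lambda_1,\lambda_2>0$,
\begin{equation}\label{eq:second}
\nabla^2\psi[\zeta,\zeta]\le0,\qquad\text{where}\quad\zeta=\big(\lambda_1p_1,\lambda_2p_2,\lambda_1|p_1|^2,\lambda_2|p_2|^2\big).
\end{equation}

To see this, make the maximum strict by subtracting a quartic term from $\psi$. Let $h_i=h\lambda_i|p_i|$, $V_1=\max_{B(\cdot,h_1)}v_1$ and $V_2=\min_{B(\cdot,h_2)}v_2$. With $V_i$ in place of $v_i$ there are maximum points $(x_h,y_h)\to(x,y)$ as $h\to0$. Write $P=(x_h,y_h,V_1(x_h),V_2(y_h))$. Let the maximum of $V_1$ on $B(x_h,h_1)$ be $V_1(x_h)+s_1$, attained at $x_h+\alpha_1$. Let the minimum of $V_2$ on $B(y_h,h_2)$ be $V_2(y_h)-s_2$, attained at $y_h-\alpha_2$. By~\eqref{eq:AS}, $V_1\ge V_1(x_h)-s_1$ and $V_2\le V_2(y_h)+s_2$ on these balls. The monotonicity of $\psi$ therefore gives
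\begin{equation}\label{eq:pm}
\psi\big(P\pm(\alpha_1,\alpha_2,s_1,s_2)\big)\le\psi(P).
\end{equation}
By the implicit function theorem, $V_1$ is touched from above at $x_h$, and $V_2$ from below at $y_h$, by uniformly smooth functions with gradients $p_i+o(1)$. Hence
$$h\lambda_i|p_i|^2-o(h)\le s_i\le p_i\cdot\alpha_i+o(h).$$
Since $|\alpha_i|\le h_i$, it follows that $(\alpha_1,\alpha_2,s_1,s_2)/h\to\zeta$. Adding the two inequalities in~\eqref{eq:pm} proves~\eqref{eq:second}.

Fix $\mu\in\R$ and choose $\lambda_i$ so that $\lambda_1p_1\cdot e=1+\mu\delta$ and $\lambda_2p_2\cdot e=1$. Along $\zeta$, the argument of $G$ moves with velocity $\xi_\eta=(e,g)+O(\delta)$. The distance $|x-y|$ has first derivative $\mu\delta$ and second derivative $\delta(|G_x|^2-(G_x\cdot e)^2)/g^2+O(\delta^2)$. Dividing~\eqref{eq:second} by $-\delta$, we get
$$
\nabla^2G[\xi_\eta,\xi_\eta]+\frac{|G_x|^2-(G_x\cdot e)^2}{g}+2\mu\,\xi_\eta\cdot\nabla G\ge-O(\delta).
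$$
Let $\eta\to0$ along a sequence for which $e$ converges to some $\nu$. The sequence does not depend on $\mu$, and $\mu$ is arbitrary, so both assertions follow.
\end{proof}

We will always define $G$ implicitly by an equation $F(x,w,G)=0$, where $F=F(x,w,L)$ has $F_L<0$. With $L=G$, and with $\nabla$ acting on $(x,w)$ only, the conclusion reads
\begin{equation}\label{eq:B}
\xi\cdot\nabla F=0,\qquad \nabla^2F[\xi,\xi]+\frac{|F_x|^2-L^2F_w^2}{L|F_L|}\ge0.
\end{equation}

\section{Proof of Theorem~\ref{thm:three}}\label{sec:three}

Fix $k>1$. For $L>0$ and $w\in\R$ write $R=(L/k)^{1/(k-1)}$ and $q=w/R^k$, and define
\begin{equation}\label{eq:F}
F(x,w,L)\eqdef|x|^2-\frac{kw^2}{L^2}-\Big(1-\frac1k\Big)R^2=|x|^2-R^2+D,\qquad D\eqdef\frac{R^2(1-q^2)}k.
\end{equation}
For $\xi=(\nu,L)$ with $|\nu|=1$, direct differentiation gives
\begin{equation}\label{eq:identities}
LF_L=-2D,\qquad\nabla^2F[\xi,\xi]=2-2k,\qquad|F_x|^2-L^2F_w^2=4F+4(k-1)D.
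\end{equation}
Thus the inequality in~\eqref{eq:B} is an equality on $\{F=0\}$, for every $\nu$ and in every dimension.

When $|q|=1$ we have $F=|x|^2-|w|^{2/k}$. So for $x\ne0$ and $|w|\le|x|^k$ there is a unique $L=G(x,w)$ with $|q|\le1$ and $F=0$. From now on $G$ denotes this function. It is continuous, even in $w$, nonincreasing in $|w|$, and smooth where $|w|<|x|^k$. Also
\begin{equation}\label{eq:Gbounds}
k\le\frac{G(x,w)}{|x|^{k-1}}\le k\Big(\frac k{k-1}\Big)^{(k-1)/2}.
\end{equation}

We recall Aronsson's solution~\cite{Aro}. For $\psi\in[0,\pi]$ put
$$
\varrho(\psi)=\sqrt{1-\frac{\sin^2\psi}k},\qquad
\vartheta(\psi)=\sqrt{1-\frac1k}\int_0^\psi\frac{\sin^2t\,dt}{k-\sin^2t},\qquad
f_k(\vartheta(\psi))=\frac{\cos\psi}{\varrho(\psi)^k}.
$$
The function $f_k$ is defined on $[0,\Theta]$, where
$$
\Theta=\Theta(k)\eqdef\vartheta(\pi)=\pi\Big(1-\sqrt{1-1/k}\Big).
$$
Note that $\Theta(k_j)=\Theta_j$ and $\Theta(4/3)=\pi/2$. One computes $f_k'=-\sqrt{k(k-1)}\,\varrho^{-k}\sin\psi$. So $f_k$ decreases from $1$ to $-1$, vanishes at $\Theta/2$, and is locally Lipschitz in $(k,\vartheta)$. For a unit vector $a$ let
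$$
U_a(x)\eqdef|x|^kf_k(\angle(x,a)),\qquad\angle(x,a)\le\Theta.
$$
Given $R>0$ and a unit vector $e\perp a$, we call the curve
$$
\psi\mapsto R\varrho(\psi)\big(a\cos\vartheta(\psi)+e\sin\vartheta(\psi)\big)
$$
an {\bf arc}. The formula for $f_k'$ shows that arcs are gradient lines of $U_a$, and that on them $U_a=R^k\cos\psi$ and $|\nabla U_a|=kR^{k-1}$. Hence $|\nabla U_a|=G(x,U_a)$, and $\Delta_\infty U_a=0$ for $0<\angle(x,a)<\Theta$. On the axis the gradient is radial and $U_a=|x|^k$ is convex, so $U_a$ is subharmonic there too.

\begin{proposition}\label{prop:contact}
Let $W=\{r_1<|x|<r_2\}\subseteq\Omega$, where $0\le r_1<r_2\le\infty$, and suppose that
\begin{equation}\label{eq:dominated}
|u|\le|x|^k\quad\text{and}\quad\LL u\le G(x,|u|)\qquad\text{on }W.
\end{equation}
Let $\Gamma$ be the set of $(x,|u(x)|)$ with $x\in W$, $0<|u(x)|<|x|^k$ and $\LL u(x)=G(x,|u(x)|)$.
\begin{enumerate}
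\item Through each point of $\Gamma$ passes the graph of $R^k\cos\psi$ over an arc, and it stays in $\Gamma$ as long as $0<\psi<\pi/2$ and the arc stays in $W$.
\item If $(x,w)\in\Gamma$, $\lambda\ge1$ and $\lambda x\in W$, then $(\lambda x,\lambda^kw)\in\Gamma$.
\item If one of the inequalities~\eqref{eq:dominated} is an equality at $x_0$, then $\Gamma$ contains points $(x,w)$ with $|x|$ arbitrarily close to $|x_0|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $\Gamma$ is relatively closed in $\{x\in W,\ 0<w<|x|^k\}$. Define $\Gamma_0$ in the same way as $\Gamma$, but allowing $|u(x)|=0$.

\smallskip\noindent{\bf Step 1: test functions.} Suppose that a smooth $\varphi$ has a local maximum on $\Gamma_0$ at $(x_0,w_0)$, and that either $w_0>0$ or $\varphi$ is even in $w$. Let $L=G(x_0,w_0)$. We claim that there is $\xi=(\nu,L)$ with $|\nu|=1$ such that, at $(x_0,w_0)$,
\begin{equation}\label{eq:V}
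x_0\cdot\nu=\frac{kw_0}L,\qquad\nabla^2\varphi[\xi,\xi]+\frac2D\,(x_0,kw_0)\cdot\nabla\varphi\le0.
\end{equation}
We may assume that the maximum is strict and equals $0$. Fix $L_-$ slightly less than $L$. Near $x_0$ the function $\Phi=F(x,|u|,\max\{\LL u,L_-\})$ is lower semicontinuous and nonnegative, and it vanishes exactly over $\Gamma_0$. So $\Phi-\e\varphi(x,|u|)$ has a local minimum $c_\e\le0$ at a point $x_\e\to x_0$. There $0\le\Phi\le\e\varphi=o(\e)$, and $\LL u(x_\e)\to L$.

Proposition~\ref{prop:bernstein} applies at $x_\e$ to the function defined by $F-\e\varphi-c_\e=0$. Its monotonicity hypothesis holds for small $\e$ by the assumption on $w_0$ and $\varphi$. By~\eqref{eq:B} and~\eqref{eq:identities}, we have $x\cdot\nu=kw/L+O(\e)$ and
$$
\frac{2\Phi}D-\e\nabla^2\varphi[\xi,\xi]-\frac{2\e}D\,(x,kw)\cdot\nabla\varphi+O(\e^2)\ge0.
$$
Dividing by $\e$ proves~\eqref{eq:V}.

\smallskip\noindent{\bf Step 2: proof of (1).} Let $\Xi(x,w)=\{(\nu,G):|\nu|\le1,\ x\cdot\nu=kw/G\}$. Using~\eqref{eq:test} in~\eqref{eq:V} and letting $J\to\infty$, we see that every proximal normal to $\Gamma$ is orthogonal to an element of $\Xi$. By Lemma~\ref{lem:viable}, applied to $\pm\Xi$, a trajectory $(x(t),w(t))$ of $\Xi$ in $\Gamma$ passes through each point of $\Gamma$. Elements of $\Xi$ are orthogonal to $\nabla F$, so $G$ is constant on the trajectory. Hence $w(t)$ and $|x(t)|$ evolve exactly as they do along an arc traversed with unit speed. As $|x'|\le1$, the angular speed of $x(t)$ is at most that of the arc.

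Suppose that $\angle(x(t_1),x(t_2))$ is smaller than the corresponding angle on the arc. Then $x(t_1)$ and $x(t_2)$ are joined by a planar curve $c$ with $|c(t)|=|x(t)|$ and $\sup|c'|<1$. The function $y=|u(c)|$ satisfies $y'\le|c'|\,G(x(t),y)$, whereas $w'=G(x(t),w)$. Since $y(t_1)=w(t_1)$, this gives $y(t_2)<w(t_2)$, which is absurd. So $x/|x|$ runs along a great circle at the same rate as on the arc, and (1) follows.

\smallskip\noindent{\bf Step 3: proof of (2).} Fix $(x_0,w_0)\in\Gamma$. We first show that nearby arcs in $\Gamma$ are nearly parallel, by the argument behind Mather's graph theorem~\cite{Mat}.

Let $c(t)$ be the unit speed arc through a nearby point $x=c(0)$, oriented so that $|u|$ increases, with tangent $\nu$ and slope $L$. Fix a small $\tau>0$. For $y$ near $x$, solve $w'=G(c_y,w)|c_y'|$ along $c_y(t)=c(t)+(1+t/\tau)(y-x)$, starting from $w(-\tau)=|u(c(-\tau))|$. By~\eqref{eq:dominated}, $w(0)$ is a smooth function of $y$ that touches $|u|$ from above at $x$. Starting from $c(\tau)$ instead gives a smooth function touching from below. Their common gradient is $L\nu$, since its length is at most $L$ and its $\nu$-component is $L$. Thus, uniformly in $x$,
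\begin{equation}\label{eq:taylor}
|u(y)|=|u(x)|+L\nu\cdot(y-x)+O(|y-x|^2).
\end{equation}
Comparing these expansions at two points shows that $L\nu$ is a Lipschitz function on $\Gamma$ near $(x_0,w_0)$.

Write the arc through $(x_0,w_0)$ as $x=\gamma(w)$. Let $\nu_0$ and $\kappa=L^2\gamma''(w_0)$ be its unit tangent and curvature vector at $x_0$, and put $\xi_0=(\nu_0,L)$. Differentiating $x\cdot\nu=kw/L$ gives $x_0\cdot\kappa=k-1$. Since the arc is planar and $|x_0|^2-(x_0\cdot\nu_0)^2=(k-1)D$, we get
\begin{equation}\label{eq:scaling}
(x_0,kw_0)=\frac{kw_0}L\,\xi_0+D\,(\kappa,0).
\end{equation}

Let $\omega=(\omega_x,\omega_w)$ be a proximal normal to $\Gamma$ at $(x_0,w_0)$. By (1), $\omega\cdot\xi_0=0$. Put $X=x-\gamma(w)$. Along a nearby arc of $\Gamma$ we have $|dX/dw|\le C|X|$, and $\omega_x\cdot X\le C|X|^2$ when $w=w_0$. So $\omega_x\cdot X\le C|X|^2+C|X||w-w_0|$ on $\Gamma$ near $(x_0,w_0)$. Together with~\eqref{eq:taylor}, this shows that for each $\eta>0$ there is $C_\eta$ such that, for every $J>0$,
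$$
\varphi=\omega_x\cdot X-C_\eta|X|^2-\eta(w-w_0)^2+J\big(w-w_0-L\nu_0\cdot(x-x_0)\big)^2
$$
has a local maximum on $\Gamma$ at $(x_0,w_0)$. Its gradient there is $\omega$. The last term contributes $2JL^2(1-\nu\cdot\nu_0)^2\ge0$ to~\eqref{eq:V}, so $\nu\to\nu_0$ as $J\to\infty$. By~\eqref{eq:scaling}, the limit of~\eqref{eq:V} gives
$$-\omega_x\cdot\kappa-2\eta L^2+2\,\omega_x\cdot\kappa\le0.$$
Hence $\omega\cdot(x_0,kw_0)=D\,\omega_x\cdot\kappa\le0$. Lemma~\ref{lem:viable}, applied to the vector field $(x,kw)$, proves (2).

\smallskip\noindent{\bf Step 4: proof of (3).} By scaling let $|x_0|=1$. Suppose that $\Gamma$ has no points over a neighborhood of a closed annulus $W'\subseteq W$ around the unit sphere. Then neither does $\Gamma_0$, since otherwise $\varphi=w^2$ would violate~\eqref{eq:V}. So $|u(x_0)|=1$, and $|u|\le|x|^k$ implies $\LL u(x_0)\ge k$.

Choose small constants $\tau\le1/8$, then $\e$, then $\alpha$. Write $s=\log R$, and put
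$$
\sigma=1-q+\alpha-s^2,\qquad\beta=\e\max\{\sigma,0\}^{7/4}.
$$
With $w=|u(x)|$, minimize $F-R^2\beta$ over the compact set of $(x,L)$ satisfying
$$
x\in W',\qquad L\le\LL u(x),\qquad|s|\le\tau,\qquad1-\tau^2\le q\le1+\alpha/2.
$$
The pair $(x_0,k)$ shows that the minimum $c$ is at most $-\e\alpha^{7/4}$. Where $q\le1$ we have $F\ge0$. Where $q>1$ we have $F\ge R^2(q^{2/k}-1+(1-q^2)/k)\ge-C\alpha^2$. So a minimizer has $\sigma\ge3\alpha/4$, and therefore $q\le1+\alpha/4$.

Where $q\le1-\tau^2/2$, the function $F$ has a positive lower bound independent of $\e$ and $\alpha$, because $\Gamma$ is empty over $W'$. So a minimizer has $q>1-\tau^2/2$, and $\sigma>0$ then forces $|s|<\tau$. Also $|x|=1+O(\tau+\e)$, so $x$ is interior to $W'$.

Write $F-R^2\beta=|x|^2-R^2\phi(q,s)$ with $\phi=1-(1-q^2)/k+\beta$, and let primes denote derivatives in $\sigma$. Then $L\partial_L(R^2\phi)=R^2Q/(k-1)$, where
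$$
Q=2\phi+\phi_s-kq\phi_q=2(1-1/k)(1-q^2)+2\beta+(kq-2s)\beta'.
$$
At the minimizer, $1-q\ge\sigma-\alpha$, $kq-2s\ge1/2$ and $\beta'\ge\e\alpha^{3/4}\ge10\alpha$. Hence
\begin{equation}\label{eq:Q}
Q\ge2(1-1/k)(1+q)\sigma>0.
\end{equation}
Thus $F-R^2\beta$ is decreasing in $L$, so $L=\LL u(x)$. Since also $\phi_q>0$, Proposition~\ref{prop:bernstein} applies to the function defined by $F-R^2\beta-c=0$. As $|x|^2\le R^2\phi$, inequality~\eqref{eq:B} yields
$$
0\le2-k^2\phi_{qq}+(k-1)\frac{4\phi-k^2\phi_q^2}Q=-k^2\beta''+(k-1)\frac{(2kq+4s)\beta'-k^2\beta'^2}Q.
$$
Since $\beta''=3\beta'/(4\sigma)$, this and~\eqref{eq:Q} give $\frac32k(1+q)\le2kq+4s$. That is, $k(3-q)\le8s\le1$, a contradiction.
\end{proof}

We can now define $A_k$. For $|y-x|=r$ and $w=d(u(x),u(y))$, consider the infimum of the $\lambda>0$ for which
$$
w\le\lambda r^k\qquad\text{and}\qquad\LL u(y)\le\lambda G(y-x,w/\lambda).
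$$
The last expression is continuous and strictly increasing in $\lambda$. So the infimum is a continuous function of $(k,\,w/r^k,\,\LL u(y)/r^{k-1})$, nondecreasing in the last variable, and hence is upper semicontinuous in $y$. Let $A_k(x,r)$ be its maximum over $|y-x|=r$. It is continuous in $k$, and by~\eqref{eq:slope} and~\eqref{eq:Gbounds},
\begin{equation}\label{eq:AM}
M(x,r)\le r^kA_k(x,r)\le2M(x,2r).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take $x=0$ and $o=u(0)$. Suppose that the maximum of $A_k$ on $[r_1,r_2]$ is positive and is attained in the interior. Rescale $d$ so that it equals $1$. By Proposition~\ref{prop:contact}(3), $\Gamma$ is nonempty. By part (2), it has points arbitrarily close to the outer sphere. Upper semicontinuity gives $A_k(0,r_2)\ge1$.
\end{proof}

\section{Local finiteness and tangent maps}

Let $u$ be nonconstant. By Theorem~\ref{thm:three}, either $A_k(x,\cdot)$ is nondecreasing, or $A_k(x,r_1)>A_k(x,r_2)$ for some $r_1<r_2$. In the second case it is nonincreasing on $(0,r_1]$, and~\eqref{eq:AM} gives
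\begin{equation}\label{eq:lower}
M(x,R)\le2(R/r)^kM(x,2r)\qquad(2r\le R\le r_1).
\end{equation}
The second case occurs whenever
\begin{equation}\label{eq:open}
r_1^{-k}M(x,r_1)>2r_2^{-k}M(x,2r_2).
\end{equation}
This condition is open in $x$, and it holds for large $k$ if $M(x,r_1)>0$.

It follows that if $u$ is constant near $x$, then it is constant on $B(x,r_1)$ whenever $B(x,4r_1)\subseteq\Omega$. By connectedness, $u$ is therefore constant on no open set. It also follows that $u$ is {\bf doubling}: locally there is $\Lambda$ such that $M(y,2\rho)\le\Lambda M(y,\rho)$ for all $y$ and all small $\rho$.

For each $k>1$, the two cases give $M(x,r)\le Cr^k$ or $M(x,r)\ge cr^k$ for small $r$. So $\ord(x)$ exists and lies in $[1,\infty)$. If $k>\ord(x)$ then~\eqref{eq:open} holds for some $r_1<r_2$. If $1<k\le\ord(x)$ then $A_k(x,\cdot)$ is nondecreasing, the endpoint following from continuity in $k$. Together with~\eqref{eq:cone} this gives, for $1\le k\le\ord(x)$,
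\begin{equation}\label{eq:upper}
M(x,r)\le2(r/R)^kM(x,2R)\qquad(r\le R,\ B(x,2R)\subseteq\Omega).
\end{equation}
Since~\eqref{eq:upper} passes to limits, the order is upper semicontinuous, jointly in the point and the mapping.

The next lemma says that no branch is visited negligibly.

\begin{lemma}\label{lem:branch}
Suppose that $B(z,4r)\subseteq\Omega$, and that $M(y,2\rho)\le\Lambda M(y,\rho)$ for $y\in B(z,2r)$ and $\rho\le r$. Fix a branch at some $t\in T$. Let $h=d(t,u)$ on its preimage and $h=0$ elsewhere. If $z\in\partial\{h>0\}$ then
$$\max_{B(z,r)}h\ge\eta M(z,r),$$
where $\eta>0$ depends only on $\Lambda$.
\end{lemma}

\begin{proof}
The function $h$ is continuous and subharmonic. By density we may assume that $z$ lies on the boundary of an open ball contained in $\{h>0\}$. Write $H(\rho)=\max_{B(z,\rho)}h$. Choose $\delta=2^{-l}\le1/(4\Lambda)$, and let $\eta=1/(4\Lambda^{l+1})$. If $\{h>0\}\cap B(z,\rho)$ contains a ball $B(y,\delta\rho)$, then
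$$
M(z,\rho)\le2M(y,2\rho)\le2\Lambda^{l+1}M(y,\delta\rho)\le H(\rho)/\eta.
$$
In particular $H(\rho)\ge\eta M(z,\rho)$ for all small $\rho$.

Suppose that $H(\rho)<\eta M(z,\rho)$ for some $\rho\le r$. Then each point of $B(z,\rho/2)$ is within $\delta\rho$ of a zero of $h$. Applying~\eqref{eq:cone} at that zero, with radius $\rho/4$, gives
$$H(\rho/2)\le4\delta H(\rho)<\eta M(z,\rho/2).$$
Iterating this contradicts the previous paragraph.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
It remains to prove local finiteness. For small $r$, root the compact subtree $S=u(B(x,r))$ at $u(x)$. It is the union of the segments from the root to its leaves. Given $m$ leaves other than the root, cut just below each of them to obtain $m$ disjoint branches that avoid the root. The preimage of each has a boundary point in $B(x,r)$. By Lemma~\ref{lem:branch}, $u(B(x,2r))$ enters each branch to a depth $c>0$ independent of the choices. This compact set therefore contains $m$ points at mutual distances at least $2c$, so $m$ is bounded.
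\end{proof}

From now on the target is a {\bf star}: finitely many half-lines, its legs, glued at $o$. For a mapping $v$ into a star, let $v_i=|v|$ where $v$ is in leg $i$ and $v_i=0$ elsewhere. We call $\{v_i>0\}$ phase $i$, and put $\widehat v_i=2v_i-|v|$. For $t$ on leg $i$ we have $d(t,v)=\max\{|t|-\widehat v_i,\,v_i-|t|\}$. It follows, when there are at least two legs, that $v$ is $\infty$-harmonic if and only if every $\widehat v_i$ is superharmonic.

\begin{lemma}\label{lem:phases}
Suppose that $\infty$-harmonic mappings $v^l$ into a star are uniformly doubling and converge locally uniformly to a nonconstant $v$. If $y_l\to y$, and $y_l$ is in the closure of phase $i$ of $v^l$, then $y$ is in the closure of phase $i$ of $v$.
\end{lemma}

\begin{proof}
Otherwise $v_i=0$ on a small ball $B(y,2\rho)$. Another phase of $v$ meets $B(y,\rho)$, since $v$ is not constant there. So for large $l$ this ball contains a boundary point of $\{v^l_i>0\}$. By Lemma~\ref{lem:branch}, $\max_{B(y,2\rho)}v^l_i$ is bounded away from zero, a contradiction.
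\end{proof}

An $\infty$-harmonic mapping $v$ from $\R^n$ to a star is {\bf conical of order $k$} if $v(0)=o$ and $cr^k\le M(0,r)\le Cr^k$ for all $r>0$, with $c,C>0$. Suppose that
\begin{equation}\label{eq:moving}
x_l\to x,\qquad r_l\to0,\qquad u(x_l)=u(x),\qquad\ord(x_l)\ge\ord(x)=k.
\end{equation}
By doubling and~\eqref{eq:slope}, a subsequence of $u(x_l+r_l\,\cdot)/M(x_l,r_l)$ converges. The limit inherits~\eqref{eq:upper} with exponent $k$, and~\eqref{eq:lower} with every exponent greater than $k$, at all scales. So it is conical of order $k$. In particular tangent maps at $x$ are conical, and by Lemma~\ref{lem:phases} they have exactly $N(x)$ phases.

Let $v$ be conical of order $k$. For any $z$ and any $k'>k$ we have $A_{k'}(z,r)\to0$ as $r\to\infty$, so $A_{k'}(z,\cdot)$ is nonincreasing. Thus $v$ is uniformly doubling at all points and scales. If $k>1$, it follows that $A_k(0,\cdot)$ is both nonincreasing and nondecreasing. We always normalize $v$ so that $A_k(0,\cdot)\equiv1$. Then $A_k(z,r)\to1$ as $r\to\infty$ for every $z$, and the same reasoning shows that
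\begin{equation}\label{eq:recenter}
A_k(z,\cdot)\equiv1\qquad\text{for every }z\in Z(v)\eqdef\{z:\ord_v(z)\ge k\}.
\end{equation}

\section{The structure of conical mappings}

For a normalized conical $v$ of order $k>1$, let $\Theta=\Theta(k)$, and define the compact set
$$
\A\eqdef\{a\in S^{n-1}:\ |v(ra)|=r^k\text{ for all }r>0\}.
$$

\begin{proposition}\label{prop:skeleton}
The set $\A$ is nonempty. Let $a\in\A$ lie in phase $i$. Then $\widehat v_i\ge U_a$ on $\{\angle(x,a)\le\Theta\}$. Moreover, there is a set $E$ of unit vectors orthogonal to $a$, with $0\in\operatorname{conv}E$, such that for each $e\in E$ we have $\widehat v_i=U_a$ on the sector
$$\{r(a\cos\vartheta+e\sin\vartheta):\ r\ge0,\ 0\le\vartheta\le\Theta\}.$$
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:contact} on $\R^n\setminus\{0\}$. It gives arcs in $\Gamma$ with $R$ arbitrarily small, together with all their enlargements. Their endpoints at $\psi=0$ give unit vectors $a_R$ such that $|v(ra_R)|=r^k$ for $r\ge R$. Any limit of $a_R$ as $R\to0$ belongs to $\A$.

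Next fix a small $\theta>0$, and let $\lambda=1/f_k(\theta)>1$ and $U^\theta=\lambda|x|^kf_k(\angle(x,a)+\theta)$. The function $G_\lambda(x,w)=\lambda G(x,w/\lambda)$ is smooth for $|w|<\lambda|x|^k$. Off the axis $|\nabla U^\theta|=G_\lambda(x,U^\theta)$, while $\LL\widehat v_i\le G_\lambda(x,\widehat v_i)$. Every point with $\angle(x,a)<\Theta-\theta$ is reached by descending a gradient line of $U^\theta$ from the axis, where $U^\theta=\widehat v_i$. Comparison for ordinary differential equations gives $\widehat v_i\ge U^\theta$. Letting $\theta\to0$ gives $\widehat v_i\ge U_a$.

Let $E(r)$ be the compact set of unit $e\perp a$ such that $\widehat v_i$ vanishes at $r(a\cos\frac\Theta2+e\sin\frac\Theta2)$. By Lemma~\ref{lem:bony}, $\widehat v_i=U_a$ on the whole arc through such a point. The half of this arc on which $U_a>0$ then lies in $\Gamma$, so $E(r)$ increases with $r$ by Proposition~\ref{prop:contact}(2). It suffices to show that $0\in\operatorname{conv}E(r)$ for every $r$, since we can then take $E=\bigcap_rE(r)$.

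Suppose not. After rescaling, there are a unit vector $y\perp a$ and $\gamma>0$ such that $e\cdot y\le-2\gamma$ for all $e\in E(1)$. We will fit a wider cone into phase $i$ by tilting its axis towards $y$. Let $a_\e=a\cos\e+y\sin\e$, and define $k_\e$ by $\Theta(k_\e)=\Theta+\gamma\e$, so that $c\e\le k-k_\e\le C\e$. Put $\vartheta_\e=\angle(x,a_\e)$ and $V=|x|^{k_\e}f_{k_\e}(\vartheta_\e)$. Fix $\delta\in(0,1)$, and consider
$$
K=\{\delta\le|x|\le1,\ \vartheta_\e\le\Theta(k_\e)/2\}.
$$
Below, $\e$ is small depending on $\delta$, but $c$ and $C$ do not depend on $\delta$. On $K$,
\begin{equation}\label{eq:close}
\widehat v_i\ge U_a\ge V-C\e|x|^k\big(1+\big|\log|x|\big|\big).
\end{equation}

Write $x=|x|(a\cos\vartheta+e\sin\vartheta)$ and let $\mathcal N=\{e\cdot y<-\gamma,\ |\vartheta-\Theta/2|<\Theta/4\}$. On $\mathcal N$ we have $\vartheta_\e=\vartheta-\e\,e\cdot y+O(\e^2)\ge\vartheta+\gamma\e/2$. Hence $0\le\Theta(k_\e)/2-\vartheta_\e\le\Theta/2-\vartheta$ on $K\cap\mathcal N$. The function $f_k(\Theta(k)/2-t)/t$ is smooth and positive in $(k,t)$ for $0\le t\le\Theta/4$, so
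$$
0\le f_{k_\e}(\vartheta_\e)\le(1+C\e)f_k(\vartheta)\qquad\text{on }K\cap\mathcal N.
$$
On the compact set $\{\delta\le|x|\le1,\ \vartheta\le\Theta/2\}\setminus\mathcal N$ the function $\widehat v_i$ is positive, because $E(r)\subseteq E(1)$ for $r\le1$. So for small $\e$ it is positive on $K\setminus\mathcal N$, and it is at least $c$ on the part of this set where $|x|=1$.

Together with~\eqref{eq:close}, these facts show that $\widehat v_i\ge0$ on $K$ and that $\widehat v_i\ge(1-C\e)V$ on $K\cap\{|x|=1\}$. Since $V$ vanishes on the lateral boundary of $K$, the inequality
$$
\widehat v_i\ge(1-C\e)V-C\e\delta^k(1+|\log\delta|)
$$
holds on $\partial K$. As $V$ is subharmonic, it holds on $K$. Evaluate it at $ra_\e$, where $\widehat v_i\le r^k$, and let $\e\to0$. The terms of first order in $\e$ give
$$r^k\big(c\log(1/r)-C\big)\le C\delta^k(1+|\log\delta|)\qquad(\delta<r<1).$$
This is false if first $r$ and then $\delta$ are chosen small.
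\end{proof}

We record two consequences. The first comes from $\widehat v_i\ge U_a$, and the second from the far edges $b=a\cos\Theta+e\sin\Theta$ of the sectors:
\begin{gather}
a\cdot b\le\cos\Theta\quad\text{if $a,b\in\A$ lie in different phases},\label{eq:sep}\\
a\cos\Theta\in\operatorname{conv}\{b\in\A:\ a\cdot b=\cos\Theta,\ b\text{ is not in the phase of }a\}.\label{eq:bal}
\end{gather}

\begin{lemma}\label{lem:spine}
Let $v$ be conical of order $k>1$. Then $a\cdot z\le0$ for all $a\in\A$ and $z\in Z(v)$, and $Z(v)$ spans a space of dimension at most $n-2$. If the dimension is $n-2$, then $Z(v)^\perp$ is tiled by sectors as in Proposition~\ref{prop:skeleton}, and $k=m^2/(4m-4)$ for an integer $m\ge3$.
\end{lemma}

\begin{proof}
By~\eqref{eq:recenter}, $r^k-|v(z)|\le d(v(z),v(ra))\le|ra-z|^k$. Letting $r\to\infty$ gives $a\cdot z\le0$.

Take $z_0$ in the relative interior of the convex cone generated by $Z(v)$, and let $\mu=\max_{a\in\A}a\cdot z_0\le0$. By~\eqref{eq:bal}, $\mu\cos\Theta\le\mu$, so $\mu=0$. Any $a\in\A$ with $a\cdot z_0=0$ is orthogonal to $Z(v)$. So is every $b$ that has positive weight in~\eqref{eq:bal} for this $a$. Since $0<\Theta<\pi$, we get $\dim Z(v)^\perp\ge2$.

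If $Z(v)^\perp$ is a plane, then each $a\in\A$ in it has a sector on both sides within this plane. The sectors thus follow one another around it. Since $|v|<|x|^k$ in their interiors, $\Theta=2\pi/m$ for an integer $m$, which is the stated value of $k$.
\end{proof}

\begin{proposition}\label{prop:simplex}
Let $v$ be conical of order $k<4/3$. Then $k=k_j$ for some $j\le n$, and $v$ has exactly $j+1$ phases. They contain the open cones of half-angle $\Theta_j/2$ around the vertices of a regular $j$-dimensional simplex centered at $0$.
\end{proposition}

\begin{proof}
Suppose first that $k=1$. By~\eqref{eq:Gbounds}, as $k'\downarrow1$ the nonincreasing functions $A_{k'}(0,r)$ converge to $\max_{|x|=r}\max\{\LL v,|v|/r\}$. By upper semicontinuity at $0$, the mapping $v$ is therefore $L$-Lipschitz with $L=\LL v(0)$. By~\eqref{eq:slope}, $M(0,r)=Lr$ for all $r$. Compactness gives a ray on which $\widehat v_i(ra)=Lr$, and the Lipschitz bound then gives $\widehat v_i\ge La\cdot x$. By Lemma~\ref{lem:bony}, equality holds on the whole line $\R a$. The Lipschitz bound now gives $\widehat v_i=La\cdot x$ everywhere, which is the assertion for $j=1$.

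Suppose now that $1<k<4/3$, so that $c\eqdef\cos\Theta\in(-1,0)$. Fix $a\in\A$ and write $ca=\sum\lambda_lb_l$ as in~\eqref{eq:bal}. If $a'\in\A$ is in the phase of none of the $b_l$, then~\eqref{eq:sep} gives $c\,a\cdot a'\le c$, so $a'=a$. In particular $a$ is the only element of $\A$ in its phase. This holds for every element of $\A$, and therefore $\A$ consists of $a$ and the $b_l$. As $a$ is arbitrary, distinct elements of $\A$ have inner product $c$. They are linearly dependent. If there are $j+1$ of them, the singularity of their Gram matrix forces $c=-1/j$, and its rank is then $j\le n$. So $k=k_j$ and $\A$ is a regular simplex. The cones lie in the phases by Proposition~\ref{prop:skeleton}.

It remains to exclude a further phase $l$. Let $\theta(x)=\min_{a\in\A}\angle(x,a)$. Since $\sum_{a\in\A}a=0$, we have $\Theta/2\le\theta\le\pi/2$ on phase $l$. As $\pi-\Theta<\Theta$, we can choose $k'>k$ and $\theta_0>\pi/2$ with $2\theta_0-\Theta<\Theta(k')$. On phase $l$, the function $H=|x|^{k'}f_{k'}(\theta_0-\theta(x))$ is comparable to $|x|^{k'}$. It is superharmonic there, being locally a minimum of planar solutions rotated around the axes $a$. The comparison principle in $\{v_l>0,\ |x|<R\}$ gives $v_l\le CR^{k-k'}H$. Letting $R\to\infty$ shows that $v_l=0$.
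\end{proof}

Let $a_1,a_2,a_3$ be unit vectors with sum zero, and let $P$ be the orthogonal projection onto their plane $\Pi$. Define $Y(x)$ to lie on leg $i$ when $a_i$ is the closest of the three to $Px$, with
\begin{equation}\label{eq:Y}
|Y(x)|=|Px|^{9/8}f_{9/8}(\angle(Px,a_i)).
\end{equation}

\begin{proposition}\label{prop:Y}
Every normalized conical mapping of order $9/8$ is of the form $Y$.
\end{proposition}

\begin{proof}
By Propositions~\ref{prop:skeleton} and~\ref{prop:simplex}, $v$ has three phases, $\A=\{a_1,a_2,a_3\}$, and $v=Y$ on $\Pi$. Call a point triple if it is in the closure of all three phases. Proposition~\ref{prop:simplex}, applied to tangent maps, shows that triple points have order at least $9/8$. By Lemma~\ref{lem:spine} they lie in $\Pi^\perp$.

We show conversely that each $z\in\Pi^\perp$ is triple. Along a sequence $R\to\infty$, the mappings $v^R=R^{-9/8}v(R\,\cdot)$ converge to a conical mapping that also equals $Y$ on $\Pi$. The limit has no triple point in $\Pi\setminus\{0\}$. So the closure of its phase $i$ misses the side opposite to $a_i$ of the triangle $\Delta=\operatorname{conv}\A$. By Lemma~\ref{lem:phases}, the same is true of $v^R$ and $\Delta+z/R$ for large $R$. The closures of the three phases cover $\R^n$, since $v$ is constant on no open set. The Knaster--Kuratowski--Mazurkiewicz lemma now gives a triple point of $v$ in $z+R\Delta$. It lies in $\Pi^\perp$, so it is $z$.

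By~\eqref{eq:recenter}, $v(z+\cdot)$ is normalized conical of order $9/8$. Let $a_i'$ be its direction in phase $i$. For $l\ne i$, evaluating $\widehat v_l\ge U_{a_l}$ at $z+ra_i'$ with $r\to\infty$ shows that $a_i'\cdot a_l\le-1/2$. Hence $a_i'\cdot a_i\ge1$, so $a_i'=a_i$. Thus $v=Y$ on $z+\Pi$.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:growth}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) was proved above, and part (2) is Proposition~\ref{prop:simplex} applied to tangent maps.

By part (2), $\Sigma=\{\ord\ge9/8\}$, which is closed. Off $\Sigma$ there are two phases, so $u$ locally takes values in a segment. The dimension bounds follow from the usual dimension reduction. Let $S\subseteq\Sigma$, and suppose that $Z(v)$ lies in a $p$-dimensional subspace for every tangent map $v$ at every point of $S$. Fix $\delta>0$. By compactness and joint upper semicontinuity of the order, for each $x\in S$ there is an integer $l$ such that for all $r\le1/l$ the set
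$$\{y\in B(x,r):\ \ord(y)\ge\ord(x)-1/l\}$$
lies within $\delta r$ of a $p$-plane through $x$. Split $S$ into countably many pieces, on each of which $l$ is constant and the order varies by less than $1/l$. Each piece lies within $\delta r$ of a $p$-plane in every small ball $B(x,r)$ centered on it. Its dimension is therefore at most $p+o(1)$ as $\delta\to0$; see~\cite[\S3.4]{Sim}. Hence $\dim S\le p$.

By Lemma~\ref{lem:spine} this applies to $\Sigma$ with $p=n-2$, and with $p=n-3$ to the points whose order is not of the form $m^2/(4m-4)$. If $n=2$ there are no such points. Moreover, a tangent map at a point of $\Sigma$ then has positive slope off the origin, and so has order $1$ there by~\eqref{eq:slope}. Upper semicontinuity shows that $\Sigma$ is discrete. This proves (3).

Finally let $\ord(x)=9/8$. By upper semicontinuity and part (2), the points of $\Sigma$ near $x$ have order $9/8$, and they are exactly the triple points. Take $x_l\in\Sigma$ tending to $x$, and $r_l\to0$. Then~\eqref{eq:moving} holds, so by Proposition~\ref{prop:Y} a subsequence of the rescaled mappings converges to some $Y$. By Lemma~\ref{lem:phases}, limits of points of $(\Sigma-x_l)/r_l$ lie in $\Pi^\perp$. Conversely every $z\in\Pi^\perp$ is such a limit, by the covering argument of Proposition~\ref{prop:Y} applied to small triangles $z+\e\Delta$.

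Thus for every $\delta>0$, all $y\in\Sigma$ near $x$, and all small $r$, the set $\Sigma\cap B(y,r)$ is within Hausdorff distance $\delta r$ of an $(n-2)$-dimensional disk of radius $r$ centered at $y$. Reifenberg's theorem~\cite{Rei,DPT} states that a closed set with this property, for $\delta\le\delta(n,\alpha)$, is locally the image of an $(n-2)$-dimensional disk under a bi-H\"older homeomorphism of exponent $\alpha$. This proves (4).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
The estimate follows from Theorem~\ref{thm:main}(2) and~\eqref{eq:upper}. For $N=2$, linear functions show that it is optimal.

Let $\{a_i\}$ be either the vertices of a regular $j$-dimensional simplex with $2\le j\le n$, or the $2n$ vectors $\pm e_1,\dots,\pm e_n$. Let $k$ be $k_j$ or $4/3$, respectively. The Voronoi cone $C_i$ of $a_i$ contains the round cone $\{U_{a_i}>0\}$. Let $U_i^+$ equal $U_{a_i}$ on this round cone and $0$ elsewhere. Let $h_i$ be the real-valued $\infty$-harmonic function in $C_i\cap B(0,1)$ with boundary values $U_i^+$. Then $h_i\ge U_i^+$, since $U_i^+$ is subharmonic. Define $u$ on $C_i\cap B(0,1)$ to be the point at height $h_i$ on leg $i$.

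The reflection in a common facet of $C_i$ and $C_l$ exchanges $h_i$ and $h_l$. Odd reflection preserves $\infty$-harmonicity, by uniqueness for the Dirichlet problem on symmetric balls. So every $\widehat u_i$ is superharmonic away from the points that lie on two facets of a cone. Two facets of $C_i$ bound a wedge of angle less than $\pi$. By comparison, $h_i$ is at most a multiple of Aronsson's positive solution in this wedge, whose degree exceeds $1$. So $\widehat u_i$ has zero derivative at the remaining points, and the viscosity inequality holds there trivially.

Thus $u$ is $\infty$-harmonic. It has $j+1$ or $2n$ phases at $0$, and $\ord(0)\le k$. Opposite cones of the second configuration share no facet, so we may send any number of opposite pairs to common legs. This gives examples for all $n+2\le N\le2n$.
\end{proof}

\end{document}
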